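\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathsf c}

\begin{document}
\title[Non-uniqueness for NLS on spheres]
{Non-uniqueness in the Energy Space for the Subcritical Nonlinear Schr\"odinger Equation on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=\pm(1+|u|^2)^{\alpha/2}u$ on the round sphere $S^d$. For every $d\ge6$ and every $0<\alpha\le2$ we construct arbitrarily small data in $H^1(S^d)$ which have a continuum of solutions in $C([0,T],H^1(S^d))$. These solutions conserve mass and energy, and each is a strong limit of smooth solutions. Thus the defocusing energy-subcritical problem is ill-posed in the sense of Hadamard, however small the power is. Uniqueness fails in the same way in $H^s(S^d)$ for all $s<\frac{d-1}4$ and $d\ge5$.
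\end{abstract}
\maketitle
{\small {\bf Keywords:} Nonlinear Schr\"odinger equation; Non-uniqueness; Energy space; Spherical harmonics.}

\section{INTRODUCTION}

The subject of this paper is the initial value problem
\begin{equation}\label{nls}
\left\{\begin{array}{l} i\partial_tu+\Delta u=F(u),\\ u(0)=\phi,\end{array}\right.
\end{equation}
on the unit sphere $S^d\subset\mathbb R^{d+1}$, with a nonlinearity of the following type.

\begin{defn}\label{class}
Let $\alpha>0$. We call $F$ a \emph{smooth nonlinearity of power $\alpha$} if $F(u)=\Psi(|u|^2)u$, where $\Psi\in C^\infty([0,\infty),\mathbb R)$ and\\
(i) $|\Psi^{(k)}(\rho)|\le C_k(1+\rho)^{\alpha/2-k}$ for all $k\ge0$;\\
(ii) $\rho^{-\alpha/2}\Psi(\rho)\to\varsigma\in\{1,-1\}$ as $\rho\to\infty$.
\end{defn}

\begin{rem}
The standard example is $F(u)=\varsigma(1+|u|^2)^{\alpha/2}u$, which is defocusing for $\varsigma=1$. Another is the power $\varsigma|u|^\alpha u$, smoothed in an arbitrarily small neighbourhood of $u=0$.
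\end{rem}

Smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_{S^d}|\nabla u|^2+\mathcal P(|u|^2),\qquad \mathcal P(\rho)=\int_0^\rho\Psi .
\]
The problem is energy-subcritical if $\alpha<\frac4{d-2}$. On $\mathbb R^d$, subcritical solutions are unique in $C([0,T],H^1)$ and depend continuously on the data (see \cite{Kato,Caz}). The defocusing subcritical problem is also globally well-posed in $H^1$ on compact surfaces \cite{BGT04}, on $\mathbb T^3$ \cite{Bo}, and on $S^3$ and $S^2\times S^1$ \cite{BGT05}. On $S^3$ this extends to the critical power \cite{PTW}. The $H^1$ theory on compact manifolds of dimension $d\ge4$ was stated as an open problem by Burq, G\'erard and Tzvetkov in \cite{BGT05}. See \cite{GP} for results in dimension four and \cite{Ge} for a survey. The known obstruction in higher dimension is the following.

\begin{thm}[\cite{BGT02}]\label{bgt}
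Let $d=6$, $0<\alpha\le1$ and $F(u)=(1+|u|^2)^{\alpha/2}u$. Then \eqref{nls} has no local flow that is uniformly continuous on bounded subsets of $H^1(S^6)$.
\end{thm}

The proof uses the harmonics $(x_1+ix_2)^n$, which concentrate on a great circle and have $L^2$ norm of order $n^{-(d-1)/4}$. Two slightly different multiples of such a function produce solutions whose phases separate quickly. Thomann \cite{Th} found similar instabilities near stable closed geodesics of surfaces.

Theorem \ref{bgt} rules out a proof of well-posedness by contraction. It does not decide well-posedness itself, since a continuous flow need not be uniformly continuous. In the defocusing case, global weak solutions exist by compactness. The remaining question is whether finite energy solutions are unique and depend continuously on the data. We show that both properties fail, for every subcritical power and on every sphere of dimension at least six.

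Write the points of $S^d$ as $(z,y)\in\mathbb C\times\mathbb R^{d-1}$, so that $\{y=0\}$ is a great circle. Let $\mathcal X_T$ be the Fr\'echet space
\[
\mathcal X_T=\bigcap_{s<\frac{d-1}4,\ p<\infty}C([0,T],H^s(S^d)\cap L^p(S^d)).
\]
For $u\in\mathcal X_T$ we have $F(u)\in C([0,T],L^2)$, so the distributional and Duhamel forms of \eqref{nls} are equivalent. Our main theorem reads as follows.

\begin{thm}\label{main}
Let $d\ge5$ and $0<\alpha\le2$, and let $F$ be a smooth nonlinearity of power $\alpha$. There are $T,C>0$ with the following property. For every $s_0<\frac{d-1}4$ and $\varepsilon_0>0$, there exist $\phi$ with $\|\phi\|_{H^{s_0}}<\varepsilon_0$ and solutions $u_\varphi\in\mathcal X_T$ of \eqref{nls}, indexed by $\varphi\in[0,\pi)$, such that\\
$(i)$ no two of them coincide on any interval $[0,t]$, $0<t\le T$;\\
$(ii)$ each of them is the limit in $\mathcal X_T$ of $C^\infty$ solutions of the equation on $[0,T]\times S^d$;\\
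$(iii)$ $|u_\varphi(t,z,y)|\le C\big(\log(e/|y|)\big)^C$.
\end{thm}

For $d\ge6$ we have $\frac{d-1}4>1$, so mass and energy pass to the limit in $(ii)$. This gives the following.

\begin{cor}\label{cor}
Let $d\ge6$, $0<\alpha\le2$ and $F(u)=\pm(1+|u|^2)^{\alpha/2}u$. Every neighbourhood of $0$ in $H^1(S^d)$ contains a datum $\phi$ with a continuum of solutions in $C([0,T],H^1(S^d))$, all of which conserve mass and energy. For no $t>0$ does the solution map on smooth data have an extension that is continuous at $\phi$ from $H^1(S^d)$ to $\mathcal D'((0,t)\times S^d)$.
\end{cor}

\begin{rem}
The range $0<\alpha\le2$ contains all subcritical powers and the critical one. Bounded solutions are unique by an $L^2$ estimate, so $(iii)$ cannot be improved to boundedness.
\end{rem}

\begin{rem}
The proof uses the smoothness of $F$ at the origin, which is also assumed in \cite{BGT05}. It does not cover the unsmoothed power $|u|^\alpha u$ with $\alpha<2$. It also says nothing about $H^1(S^4)$ or $H^1(S^5)$.
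\end{rem}

Our datum is a sum of spherical harmonics concentrated near $\{y=0\}$, with rapidly increasing degrees and slowly increasing amplitudes. We call its terms \emph{levels}. Each level is invariant under a circle action, and is unstable to perturbations that break this symmetry. When the instability of level $j+1$ saturates, it gives a small push to level $j$, which then leaves its own equilibrium. The times needed for these steps are summable. Hence the symmetry can be broken in finite time, starting from infinite frequency.

Cascades of this kind were recently used for the unforced planar Euler equations by Coiculescu \cite{Co}, Choi \cite{Ch}, and Hou, Qin, Song and Zhang \cite{HQSZ}. The scheme of \cite{Co}, with nested unstable vortex rings, is the closest to ours. The instability of a single level is a version, for general powers, of the instability of the state $z^2e^{-|z|^2/2}$ in the cubic lowest Landau level equation \cite{GHT,GGT}.

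The main difficulty is to control all levels for a fixed time, long after the high ones have left equilibrium, and for a nonlinearity that is not a polynomial. We impose a large angular momentum around the great circle. This makes the solution vanish to high order there and nearly separates the levels in space. It also makes the Schr\"odinger operator nonnegative in the frame that rotates with a given level. The remainder is measured only with rotation fields transverse to the circle. In these norms, the gain from non-resonance is enough to give a pointwise bound.

Section 2 contains the linear estimates, the finite-dimensional instability and the choice of parameters. Theorem \ref{main} is proved in Section 3.

\section{Notation and preliminaries}

\subsection{Notation}
Put $D=d-1$, $a=\alpha/2$ and $z=|z|e^{i\theta}$. The surface measure of $S^d$ is $d\theta\,dy$, and $\|\cdot\|$ is the $L^2$ norm. We write $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\ell=\log(e/|y|)$. The real differential of $F$ is $F'(u)v=F_u(u)v+F_{\bar u}(u)\bar v$. Note that $F_u$ is real and that $F_{\bar u}(e^{i\psi}u)=e^{2i\psi}F_{\bar u}(u)$. Set
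\[
\sigma=\frac D2+\frac54,\qquad k_0=\lceil3\sigma\rceil+1 .
\]
An integer $q\ge100k_0$ will be fixed in Lemma \ref{model}.

Let $Z=(Z_1,Z_2)=(y_1+iy_2,y_3+iy_4)$. A function has \emph{charge} $q'$ if the substitution $Z\mapsto e^{i\varphi}Z$ multiplies it by $e^{iq'\varphi}$. It is \emph{admissible} if it has charge $q$ and is even in $Z_1$. Let $\mathsf R_\varphi$ denote the substitution $Z_1\mapsto e^{i\varphi}Z_1$ followed by multiplication by $e^{-2i\varphi}$. Both $\Delta$ and $F$ preserve admissibility and commute with $\mathsf R_\varphi$.

Let $E_{n,m}$ be the space of spherical harmonics of degree $n$ on which $-i\partial_\theta=m$. On this space $-\Delta=\mu_n:=n(n+D)$. Let $\cV$ be the span of the monomials $Z_1^nZ_2^{q-n}$ with $n$ even and $0\le n\le q$. Counting degrees of monomials gives two facts:
\begin{equation}\label{lowest}
\begin{gathered}
E_{n,m}\text{ has no nonzero admissible element if }n<|m|+q;\\
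\text{the admissible part of }E_{m+q,m}\text{ is }z^m\cV\quad(m\ge0).
\end{gathered}
\end{equation}

\subsection{Harmonic analysis transverse to a great circle}
Let $\mathfrak X$ be the set of rotation fields $x_b\partial_{b'}-x_{b'}\partial_b$, $b<b'$, other than $\partial_\theta$. We denote by $\np^kf$ the vector of all derivatives $X_1\cdots X_kf$ with $X_1,\dots,X_k\in\mathfrak X$. Define $\omega\ge0$ by
\[
\omega^2=-\sum_{X\in\mathfrak X}X^2=-\Delta+\partial_\theta^2 .
\]
On $E_{n,m}$ we have $\omega^2=\mu_n-m^2\ge Dn$. The spectral projections of $\omega$ are written $\Pi_{<M}$, $\Pi_{\ge M}$, and so on. Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi_M=\chi(\omega/M)$. This operator commutes with complex conjugation.

\begin{lem}\label{ha}
Let $f,G$ be smooth and $M\ge1$.\\
$(i)$ $\|\np^kf\|\sim\|\omega^kf\|$.\\
$(ii)$ If $f=\Pi_{\le M}f$, then $\|\np^kf\|_{L^\infty}\lesssim M^{k+D/2+1}\|f\|$.\\
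$(iii)$ If $f$ is admissible and $k+k'\le k_0+1$, then $|\np^kf|\lesssim|y|^{k'}|\np^{k+k'}f|$. If moreover $f=\Pi_{\le M}f$ and $k+k'\le k_0$, then for each $C\ge0$
\[
\|\ell^C|y|^{-k'}\np^kf\|\lesssim(\log2M)^CM^{k+k'}\|f\| .
\]
$(iv)$ $\|[\chi_M,G]f\|\lesssim M^{-1}\|\np G\|_{L^\infty}\|f\|$.
\end{lem}

\begin{proof}
We have $\|\np f\|=\|\omega f\|$. Each $X\in\mathfrak X$ preserves $n$ and changes $m$ by at most one, so it changes $\omega^2$ by at most a factor $2$. This gives $\|\np^kf\|\lesssim\|\omega^kf\|$ by induction. The reverse inequality follows by expanding powers of $\omega^2$.

For $(ii)$ it suffices to take $k=0$. At a point $x$, choose $b$ with $|x_b|$ maximal. The $d$ rotation fields involving $x_b$ span the tangent space, uniformly in $x$. Apply successively, for each of these fields $Y$, the inequality
\[
|g(x)|^2\le\frac2\tau\int_0^\tau\big(|g|^2+\tau^2|Yg|^2\big)(e^{tY}x)\,dt .
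\]
Here we take $\tau=c/M$ if $Y\in\mathfrak X$ and $\tau=c/M^2$ if $Y=\partial_\theta$. Each $\tau Y$ is bounded on functions with spectrum in $\omega\lesssim M$, and at most one $Y$ equals $\partial_\theta$. Hence $|f(x)|^2\lesssim M^{d+1}\|f\|^2$.

For $(iii)$, let $Y_0$ generate $Z\mapsto e^{i\varphi}Z$. If $x_*$ is $\Re z$ or $\Im z$, then
\[
x_*(y_1\partial_{y_2}-y_2\partial_{y_1})=y_1(x_*\partial_{y_2}-y_2\partial_{x_*})-y_2(x_*\partial_{y_1}-y_1\partial_{x_*}),
\]
and similarly for $y_3,y_4$. Thus $|Y_0g|\lesssim|y||\np g|$ where $|z|\ge\frac12$. Elsewhere this bound is obvious. So $|g|\lesssim|y||\np g|$ whenever $g$ has nonzero charge. The complex span of $\mathfrak X$ has a basis of fields that shift the charge by $0$, $\pm1$ or $\pm2$. Since $q>2k_0+2$, we can iterate and obtain the pointwise estimate. The $L^2$ estimate follows from $(i)$ and $\ell^C\lesssim(\log2M)^C(1+M^{-1}|y|^{-1})$.

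For $(iv)$, put $S=M^2(M^2+\omega^2)^{-1}$. Then
\[
[S,G]=M^{-2}\sum_{X\in\mathfrak X}S\big(X\circ(XG)+(XG)X\big)S
\]
has norm $O(M^{-1}\|\np G\|_{L^\infty})$. Write $\chi_M=\tilde\chi(S)$ with $\tilde\chi\in C_c^\infty(\mathbb R)$. We conclude by Fourier inversion and $\|[e^{itS},G]\|\le|t|\,\|[S,G]\|$.
\end{proof}

\subsection{An unstable finite-dimensional equation}
For $h\in\cV$ and $y\in\mathbb R^D$, put $v_h(y)=h(Z)e^{-|y|^2/2}$. Equip $\cV$ with the inner product $\langle h,h'\rangle=\int_{\mathbb R^D}v_h\overline{v_{h'}}$. Let $h_n$ be the positive multiple of $Z_1^nZ_2^{q-n}$ of norm one. Let $P^\perp$ be the orthogonal projection of $\cV$ onto $h_2^\perp$. For a function $G$ on $\mathbb R^D$, define $\Theta G\in\cV$ by $\langle\Theta G,h\rangle=\int G\overline{v_h}$. Consider
\begin{equation}\label{ode}
i\frac{dc}{ds}=\cN_\infty(c):=\varsigma\,\Theta(|v_c|^\alpha v_c).
\end{equation}
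This $C^1$ equation preserves $|c|$, and it commutes with constant phases and with $\mathsf R_\varphi$. On the unit sphere modulo phases we use the chart $x=x(c)\in h_2^\perp$ given by $c=\langle c,h_2\rangle(h_2+x)$. The point $x=0$ is an equilibrium. Let $\mathcal A$ be the linearization there; it is a real-linear map. The action of one level on the level below will be described by $\cC(c)\in h_2^\perp$, where
\[
\langle\cC(c),h\rangle=-i\varsigma(1+a)\int_{\mathbb R^D}|v_c|^\alpha h_2\bar h\,dy,\qquad h\in h_2^\perp .
\]

\begin{lem}\label{model}
For all large $q$ the following holds.\\
$(i)$ There are $\Lambda\in\mathbb C$ with $\gamma:=\Re\Lambda>0$ and a real-linear surjection $\xi:h_2^\perp\to\mathbb C$ such that $\xi\mathcal A=\Lambda\xi$ and $\xi\mathsf R_\varphi=e^{-2i\varphi}\xi$. There is an $\mathcal A$-invariant splitting $h_2^\perp=E^u\oplus\ker\xi$. On $\ker\xi$, the maps $e^{s\mathcal A}$, $s\ge0$, are non-expanding for a Euclidean norm $|\cdot|_*$.\\
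$(ii)$ Consider the solutions of \eqref{ode} with $|c|=1$, $P^\perp c\not\equiv0$ and $|P^\perp c(s)|=O(e^{\gamma s/2})$ as $s\to-\infty$. There is such a solution $c_*$, and every other one has the form $e^{i\psi}\mathsf R_\varphi c_*(\cdot+s_*)$.\\
$(iii)$ There are arbitrarily large $R$ for which
\begin{equation}\label{laplace}
\int_{\mathbb R}e^{-\Lambda s/R}\,\xi\big(\cC(c_*(s))\big)\,ds\ne0 .
\end{equation}
\end{lem}

\begin{proof}
Put $I_n=\int|v_{h_2}|^\alpha|v_{h_n}|^2$ and $I_*=\int|v_{h_2}|^{\alpha-2}v_{h_2}^2\overline{v_{h_0}v_{h_4}}$. For $x=\sum x_nh_n$, the linearized equation is
\[
i\varsigma\dot x_n=\big((1+a)I_n-I_2\big)x_n+aI_*\bar x_{4-n},
\]
where the last term is present only for $n=0,4$. The ratio $|Z_1|^2/|Z|^2$ is uniformly distributed on $S^3$, so the angular integrals are Beta functions. We find
\[
\frac{I_{n+1}}{I_n}=\frac{n+1+2a}{n+1}\cdot\frac{q-n}{q-n+(q-2)a},\qquad
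\frac{I_*}{I_2}=\binom q4^{1/2}\binom q2^{-1}.
\]
Let $I_\sharp=\frac{1+a}2(I_0+I_4)-I_2$. As $q\to\infty$, we have $I_*/I_2\to1/\sqrt6$ and
\[
\frac{I_\sharp}{aI_2}\longrightarrow\frac a{2(1+2a)}+\frac{1+2a}{12(1+a)}\le\frac16+\frac18<\frac1{\sqrt6},
\]
because $0<a\le1$. Hence $|I_\sharp|<aI_*$ for large $q$. Also $I_4\ne I_0$ for large $q$, since $I_4/I_0$ is a rational function of $q$ that vanishes at $q=3$.

The system for $(x_0,\bar x_4)$ is complex-linear. Its eigenvectors are $(1,\varpi)$, where
\[
aI_*\varpi^2+2I_\sharp\varpi+aI_*=0 .
\]
The two roots are non-real and of modulus one. The corresponding eigenvalues have real part $\varsigma aI_*\Im\varpi$. Choose the root for which this is positive, call the eigenvalue $\Lambda$ and its eigenspace $E^u$, and put $\xi(x)=x_0-\varpi\bar x_4$. The other eigenvalue has real part $-\gamma$, and the coordinates $x_n$ with $n\ge6$ only rotate. This proves $(i)$.

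By the strong unstable manifold theorem \cite{HPS}, the orbits with $x(s)=O(e^{\gamma s/2})$ as $s\to-\infty$ form, near $0$, a $C^1$ surface tangent to $E^u$. This surface is invariant under $\mathsf R_\varphi$. On it, $\xi$ is a coordinate and $\frac d{ds}\log|\xi|=\gamma+o(1)$. Every nonzero orbit therefore meets each sufficiently small circle $|\xi|=\text{const}$, on which $\mathsf R_\varphi$ acts transitively. This proves $(ii)$.

We have $\cC(h_2)=0$. The inequality $\big||u+u'|^\alpha-|u|^\alpha\big||u|\lesssim|u'|(|u|+|u'|)^\alpha$ and dominated convergence show that $\cC$ is differentiable at $h_2$. The integrals in the derivative are $I_n$ and $I_*$ with one factor $e^{-|y|^2}$ removed. By homogeneity, this multiplies all of them by the same positive constant. So for $x\in E^u$, with some $c'>0$,
\[
\xi\big(\cC'(h_2)x\big)=-i\varsigma c'x_0\,\varpi\,(I_0\bar\varpi+2I_*+I_4\varpi).
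\]
The last factor has imaginary part $(I_4-I_0)\Im\varpi\ne0$. Thus $\xi(\cC(c_*(s)))$ is not identically zero. It is bounded, and it is $O(e^{\gamma s/2})$ as $s\to-\infty$. Its two-sided Laplace transform is therefore holomorphic and not identically zero where the real part of the variable lies in $(0,\gamma/2)$. The zeros are isolated, which gives $(iii)$.
\end{proof}

\subsection{Choice of the parameters}
Fix $q\ge100k_0$ as in Lemma \ref{model}. Let $\Gamma-1$ be an upper bound for $\|\mathcal A\|$ and for the Lipschitz constant of $\cN_\infty$ on $\{|h|\le3\}$. Put $\Gamma'=4q\Gamma/\gamma$. Fix $R\ge100\Gamma'$ satisfying \eqref{laplace}, and let $\epsilon=10^{-3}/(R\Gamma')$. For a large $\bar N_0$, put $\bar N_j=\bar N_0^{(1+\epsilon)^j}$. Given integers $N_j\in[\bar N_j,2\bar N_j]$, define
\begin{gather*}
\lambda_j=R^j,\qquad A_j=\lambda_j^{1/\alpha},\qquad L_j=\log N_j,\qquad B_j=\exp\sqrt{L_j},\\
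\nu_j=\mu_{N_j+q},\qquad\Omega_j=2(N_j+q)+D,\qquad K_j=N_{j+1}/N_j\sim N_j^\epsilon,\\
\eta_j=K_j^{-q-D/2},\qquad\tau_j=\frac2{\gamma\lambda_j}\log\frac1{\eta_j}.
\end{gather*}
Note that $j,\lambda_j,A_j\le L_j^C$, and that
\begin{equation}\label{disp}
\mu_{N_j+q+k}=\nu_j+k\Omega_j+k^2 .
\end{equation}
Since $\Gamma\lambda_j\tau_j\le\Gamma'\log K_j$, for large $j$ we have
\begin{equation}\label{par}
e^{\Gamma\lambda_{j-1}\tau_j}\le K_j^{\frac1{100}},\quad
e^{\Gamma\lambda_j\tau_{j-1}}\le N_j^{\frac1{500}},\quad
\tau_{j+1}\le\frac2R\tau_j,\quad
K_j^{2q}\le N_j^{\frac1{100}} .
\end{equation}

The sets $W_j=\{l\le j:N_l\ge N_j^{0.98}\}$ have at most $J=J(\epsilon)$ elements. Put $\beta=\min(\frac\epsilon{10},\frac1{100J})$. We choose the $N_l$ successively so that
\begin{equation}\label{dio}
\Big|\sum_{l-J\le l'\le l}a_{l'}\Omega_{l'}\Big|\ge N_l^{0.9}
\end{equation}
for all integers $a_{l'}$ such that $a_l\ne0$, all $|a_{l'}|\le N_l^{0.05}$, and at most one $|a_{l'}|$ exceeds $N_l^{2\beta}$. This is possible when $\bar N_0$ is large. Indeed, there are $O(\bar N_l^{0.07})$ such vectors, and each excludes $O(\bar N_l^{0.9})$ values of $N_l$.

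Finally, let $M_j^\pm=\bar N_j^{(1\pm\epsilon/4)/2}$. Let $b$ be the continuous non-increasing function on $(0,\infty)$ that equals $(M_j^-)^{-\sigma}$ on $[M_j^-,M_j^+]$, is a multiple of a power on each $[M_j^+,M_{j+1}^-]$, and is constant below $M_0^-$. Computing the exponents of these powers gives, for $1\le M'\le M$,
\begin{equation}\label{env}
M^{-\sigma}\lesssim b(M)\lesssim M^{-\sigma+\frac1{20}},\qquad b(M')\le(M/M')^{3\sigma}b(M).
\end{equation}

\section{PROOF OF THEOREM \ref{main}}

We work with finitely many levels $j_0\le j\le j_1$, where $j_0$ is large. Sums over levels and the sets $W_j$ are restricted to this range. Constants $C,c>0$ may depend on the parameters of Section 2 and on orders of differentiation. They do not depend on $j$, $j_0$, $j_1$ or $t\in[0,1]$. The proof has three parts:

\noindent Part I.\ \ \ Estimates that are uniform in the number of levels;

\noindent Part II.\ \ The cascade of instabilities;

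\noindent Part III.\ Passage to the limit.

\medskip
\noindent{\bf Part I. Uniform estimates.}

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with variable $\vartheta$ and total mass one. For $c:\mathbb T\to\cV$ put
\[
\cT_j(t)c=A_j\sum_{|k|\le N_j/2}e^{-i(\nu_j+k\Omega_j)t}z^{N_j+k}\,\hat c(k)(\sqrt{N_j}Z).
\]
By \eqref{disp}, $(i\partial_t+\Delta)\cT_jc=\cT_j(i\partial_tc+\partial_\vartheta^2c)$. Given functions $c_j(t,\vartheta)$, define
\[
U_j=\cT_jc_j,\qquad U=\sum_jU_j,\qquad V_j(t,\vartheta,y)=A_jv_{c_j(t,\vartheta)}(\sqrt{N_j}y).
\]
For $h\in\cV$ let
\begin{gather*}
\cN_j(t,h)=A_j^{-1}\Theta\,\E F(A_jv_h+\zeta_j),\qquad\cN_j^0(h)=A_j^{-1}\Theta F(A_jv_h),\\
\zeta_j(y)=\sum_{l\ne j}e^{i\psi_l}V_l(t,\vartheta_l,y/\sqrt{N_j}),
\end{gather*}
where $\E$ is the average over all $\psi_l,\vartheta_l\in\mathbb T$ with $l\ne j$. Let $\mathsf P_j$ be the orthogonal projection onto $\bigoplus_{|k|\le B_j}z^{N_j+k}\cV$, and put $\mathsf P=\sum_j\mathsf P_j$.

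Choose unit vectors $c_j^0\in\cV$. Let $u$ be the smooth admissible solution of \eqref{nls} with datum $\sum_j\cT_j(0)c_j^0$. It exists as long as it stays bounded. We define the $c_j$ by $c_j(0)=c_j^0$ and
\begin{equation}\label{red}
i\partial_tc_j+\partial_\vartheta^2c_j=\cN_j(t,c_j)+g_j,\qquad\cT_jg_j=\mathsf P_j\big(F(u)-F(U)\big),
\end{equation}
where $g_j$ is a trigonometric polynomial of degree at most $B_j$. The right-hand side is locally Lipschitz on $H^1(\mathbb T)$ and obeys Moser estimates. So the $c_j$ exist and are smooth as long as $u$ exists and their $H^1$ norms stay bounded. Then $w:=u-U$ splits as $w=w_0+r$, where $w_0(0)=r(0)=0$ and
\begin{align}
(i\partial_t+\Delta)w_0&=F(U)-\sum_j\cT_j\cN_j(t,c_j),\label{w0}\\
(i\partial_t+\Delta)r&=(1-\mathsf P)\big(F(u)-F(U)\big).\label{r}
\end{align}
In particular $\mathsf Pr=0$.

\begin{prop}\label{apriori}
There is $T\in(0,1]$ such that, for all large $j_0$, all $j_1\ge j_0$ and all choices of the $c_j^0$, the functions $u$ and $c_j$ exist on $[0,T]$ and satisfy
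\begin{equation}\label{boot}
\|c_j(t)\|_{H^1}\le\lambda_j^2\quad\text{for all }j,\qquad\|\Pi_{\ge M}w(t)\|\le b(M)\quad\text{for all }M\ge1 .
\end{equation}
\end{prop}

We assume \eqref{boot} on a subinterval $[0,T']$ and improve both bounds by a factor $\frac12$ in Lemmas \ref{slow}--\ref{rem}. Since \eqref{boot} keeps $u$ bounded for fixed $j_1$, the proposition then follows by continuity.

We first record some consequences of \eqref{boot}. Note that $\omega\ge1$ on admissible functions. Lemma \ref{ha} and \eqref{env} give
\begin{equation}\label{wpt}
\|\np^k\Pi_{[M,2M)}w\|_{L^\infty}\lesssim M^{k-1/5},\qquad|w|+|\Pi_{<M}w|\lesssim|y|^{1/5}.
\end{equation}
For the second bound, sum $\min(1,M'|y|)M'^{-1/5}$ over dyadic $M'$. Put
\[
\rho_j(y)=\min\big(\sqrt{N_j}|y|,(\sqrt{N_j}|y|)^{-1}\big).
\]
Since $|z|^{N_j+k}\le e^{-N_j|y|^2/4}$, we have $|U_j|\le L_j^C\rho_j^q$. Hence
\begin{equation}\label{upt}
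|U|+|u|\lesssim\ell^C,\qquad|F(u)-F(U)|\lesssim\ell^C|y|^{1/5}.
\end{equation}
Each Fourier coefficient of $g_j$ is therefore at most $L_j^CN_j^{-1/10}$. Also, the norm of $\zeta_j$ in $L^3(e^{-|y|^2/4}dy)$ is $O(N_j^{-c})$. Indeed, a level $l<j$ contributes $L_l^C(N_l/N_j)^{q/2}$, and a level $l>j$ contributes $L_l^C(N_j/N_l)^{D/6}$. Thus, for all $k\ge0$ and $|h|\lesssim\lambda_j^2$,
\begin{equation}\label{pert}
\|g_j\|_{H^k}\lesssim N_j^{-1/20},\qquad|\nabla_h^k(\cN_j-\cN_j^0)(t,h)|\lesssim N_j^{-c}.
\end{equation}

\begin{lem}\label{slow}
We have $\|c_j\|=1+O(N_j^{-c})$ and $\|c_j\|_{H^1}\le\frac12\lambda_j^2$. For every $k$, we have $\|c_j\|_{H^k}+\|\partial_tc_j\|_{H^k}\le L_j^{C}$.
\end{lem}

\begin{proof}
Drop the index $j$, and write \eqref{red} as $i\partial_tc+\partial_\vartheta^2c=\cN^0(c)+\mathfrak e$. By \eqref{pert} and Moser's inequality, $\|\mathfrak e\|_{H^k}$ is at most a negative power of $N$ times $C(1+\|c\|_{H^k})$. Moreover $\cN^0=\partial H/\partial\bar h$, where $H(h)=A^{-2}\int\mathcal P(A^2|v_h|^2)dy$ is phase invariant and $|H(h)|\lesssim\lambda(1+|h|^4)$. Hence $\|c\|^2$ and $\|\partial_\vartheta c\|^2+\int_{\mathbb T}H(c)$ vary by at most a negative power of $N$. Since $\int|c|^4\lesssim1+\|\partial_\vartheta c\|$, we get $\|c\|_{H^1}\lesssim\lambda$. This proves the first two assertions.

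For higher norms we use a modified energy, in the spirit of \cite{PTV}. Let $k\ge1$, $p=\partial_\vartheta^kc$ and $Y=1+\|c\|_{H^{k+1}}$. Let $\mathcal L$ be the differential of $\cN^0$ at $c$. It is symmetric for the real inner product $(\cdot,\cdot)$. With $\mathcal H=-\partial_\vartheta^2+\mathcal L$ and $\Xi=\partial_\vartheta^k\cN^0(c)-\mathcal Lp$, we have $i\partial_tp=\mathcal Hp+\Xi+\partial_\vartheta^k\mathfrak e$. Therefore
\[
\frac d{dt}(\mathcal Hp,p)=((\partial_t\mathcal L)p,p)-2\big(\mathcal Hp,i(\Xi+\partial_\vartheta^k\mathfrak e)\big).
\]
Interpolation with $H^1$ gives
\begin{align*}
\|\partial_\vartheta^nc\|&\le L^CY^{(n-1)/k}&&(1\le n\le k+1),\\
\|\partial_\vartheta^nc\|_{L^\infty}&\le L^CY^{(n-1/2)/k}&&(1\le n\le k).
\end{align*}
So the first term is at most $L^C\|\partial_tc\|\,\|p\|_{L^\infty}\|p\|\le L^CY^{2-1/(2k)}$. Every term of $\Xi$ and of $\partial_\vartheta\Xi$ contains at least two differentiated factors, of total order at most $k+1$. Thus $\|\Xi\|_{H^1}\le L^CY^{1-1/(2k)}$. Finally, $|(\mathcal Lp,p)|\le L^CY^{2-2/k}$ and $p(0)=0$. We obtain
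\[
Y(t)^2\le L^C\sup_{[0,t]}Y^{2-1/(2k)}+C\int_0^tY^2 .
\]
Young's and Gronwall's inequalities give $Y\le L^C$. The bound for $\partial_tc$ follows from the equation.
\end{proof}

For $X\in\mathfrak X$ we have $Xz=O(|y|)$. Hence Lemma \ref{slow} implies
\begin{equation}\label{beam}
|\np^kU_j|\le L_j^CN_j^{k/2}(\sqrt{N_j}|y|)^{\max(q-k,0)}e^{-N_j|y|^2/8},\qquad|\np^kU|\lesssim\ell^C|y|^{-k}.
\end{equation}

\begin{lem}\label{resid}
We have $\|\omega^{\sigma+1/4}w_0(t)\|\lesssim N_{j_0}^{-1/20}$.
\end{lem}

\begin{proof}
Write $f=\cO_j(\varepsilon)$ if $|\np^kf|\le\varepsilon L_j^CN_j^{k/2}\langle\sqrt{N_j}y\rangle^{-k'}$ for all $k,k'$, with $C=C(k,k')$. In that case
\begin{equation}\label{Oj}
\|\omega^kf\|\le\varepsilon L_j^CN_j^{k/2-D/4}\quad(k\ge0),\qquad\|\omega^{\sigma+1/4}f\|\le\varepsilon L_j^CN_j^{3/4}.
\end{equation}
So terms $\cO_j(N_j^{-0.85})$ on the right of \eqref{w0} are acceptable.

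\emph{Step 1: Fourier expansion.} We have $F(U)=\sum_j[F(U_{\le j})-F(U_{<j})]$, with the obvious notation for partial sums. Put
\[
G_j=F\Big(\sum_{l\in W_j}e^{i\psi_l}V_l(t,\vartheta_l,y)\Big)-F\Big(\sum_{l\in W_j\setminus\{j\}}e^{i\psi_l}V_l(t,\vartheta_l,y)\Big).
\]
Let $\chi_0(y)$ be a radial cutoff, supported in $|y|\le\frac12$ and equal to $1$ near $0$. We claim that, with $\psi_l=N_l\theta-\nu_lt$ and $\vartheta_l=\theta-\Omega_lt$,
\[
F(U_{\le j})-F(U_{<j})=\chi_0G_j+\cO_j(N_j^{-0.98}).
\]
Write the left side as $\int_0^1F'(U_{<j}+sU_j)U_j\,ds$, and note that $U_j=\cO_j(1)$. For $l<j$, \eqref{beam} gives
\[
|\np^kU_l|\le L_j^C(N_l/N_j)^{q/2}N_j^{k/2}\langle\sqrt{N_j}y\rangle^q .
\]
Since $(N_l/N_j)^{q/2}\le N_j^{-1}$ for $l\notin W_j$, these levels can be dropped. For $l\in W_j$ we have $U_l=\chi_0e^{i\psi_l}V_l+\cO_l(N_l^{-1})$. This follows from Lemma \ref{slow} and two elementary facts. First, $\chi_0(|z|^{N_l+k}-e^{-N_l|y|^2/2})=\cO_l(\langle k\rangle/N_l)$. Second, on $|y|\le\frac12$, multiplication by $e^{im\theta}$ preserves the bounds defining $\cO_l$ up to powers of $\langle m/N_l\rangle$, because $X\theta=O(|y|)$. The claim follows.

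Expand $G_j$ in a Fourier series in $(\psi_l,\vartheta_l)_{l\in W_j}$, with dual variables $\mathbf k=(k_l)$ and $\boldsymbol\kappa=(\kappa_l)$. Gauge invariance gives $\sum k_l=1$. After the substitution, each term of $\chi_0G_j$ has the form $e^{-i\nu t}g(t)$, where $g$ is admissible with $\theta$-frequency $m$, and
\[
m=\sum(k_lN_l+\kappa_l),\qquad\nu=\sum(k_l\nu_l+\kappa_l\Omega_l).
\]
By Lemma \ref{slow}, $g$ and $\partial_tg$ are $\cO_j((1+|\mathbf k|+|\boldsymbol\kappa|)^{-n})$ for every $n$. By \eqref{Oj}, we may therefore restrict to $\sum(|k_l|+|\kappa_l|)\le N_j^\beta$ and to the components of $g$ with $\omega\le N_j^{1/2+\beta}$.

\emph{Step 2: non-resonance.} Call such a component in $E_{n,m}$ \emph{resonant} if $n=m+q$ and both $\mathbf k$ and $\boldsymbol\kappa$ vanish outside one common index $l$. We claim that otherwise
\begin{equation}\label{nonres}
|\mu_n-\nu|\ge N_j^{0.85}.
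\end{equation}
Let $l$ be the largest index with $k_l\ne0$. Since $\mu_n=\omega^2+m^2$,
\[
\mu_n-\nu=\Big(\sum k_{l'}N_{l'}\Big)^2-\sum k_{l'}N_{l'}^2+O(N_j^{1+2\beta}).
\]
Consecutive frequencies in $W_j$ have ratio at least $N_j^{5\beta}$. If $k_l\ne1$, the term $(k_l^2-k_l)N_l^2$ dominates. If $k_l=1$ and $l'$ is the next index with $k_{l'}\ne0$, the term $2k_{l'}N_lN_{l'}$ dominates. In both cases $|\mu_n-\nu|\ge N_j^{1.96}$.

It remains to treat the case where $k_l=1$ is the only nonzero entry. Then $m=N_l+O(N_j^\beta)$ and $0\le n-m\le\omega^2/m$. So $n'=n-N_l-q$ satisfies $|n'|\le N_j^{0.03}$. By \eqref{disp},
\[
\mu_n-\nu=n'^2+(n'-\kappa_l)\Omega_l-\sum_{l'\ne l}\kappa_{l'}\Omega_{l'} .
\]
If all coefficients of the $\Omega$'s vanish, the component is resonant. Otherwise we apply \eqref{dio} at the largest index with a nonzero coefficient, and get \eqref{nonres}.

One integration by parts in time in Duhamel's formula now gains the factor $N_j^{-0.85}$. So the non-resonant components are acceptable.

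\emph{Step 3: the resonant components.} For $l\in W_j$, let $G_{j,l}(t,\vartheta_l,y)$ be the average of $e^{-i\psi_l}G_j$ over all angles except $\vartheta_l$. By \eqref{lowest}, the resonant components with index $l$ come from projecting $\chi_0\hat G_{j,l}(\kappa)e^{i(N_l+\kappa)\theta}$ onto $z^{N_l+\kappa}\cV$. Replace $|z|^{N_l+\kappa}$ by $e^{-N_l|y|^2/2}$ in the inner products defining this projection. We see that the sum of these components is
\[
\cT_l\Big(A_l^{-1}\Theta\big[G_{j,l}(t,\vartheta,\cdot/\sqrt{N_l})\big]\Big)+\cO_l(N_l^{-1}).
\]

Define $G_j^{\rm all}$ and $G_{j,l}^{\rm all}$ in the same way, using all levels up to $j$ instead of $W_j$. By telescoping and gauge invariance,
\[
\cN_l(t,c_l)=\sum_{j\ge l}A_l^{-1}\Theta\big[G^{\rm all}_{j,l}(t,\vartheta,\cdot/\sqrt{N_l})\big].
\]
If $l\in W_j$, replacing $G^{\rm all}_{j,l}$ by $G_{j,l}$ costs $L_j^CN_j^{-1}$ in every $H^k(\mathbb T)$, as in Step 1. If $l\notin W_j$, the whole term is at most $L_j^C(N_l/N_j)^{q/2}\le L_j^CN_j^{-1}$ in these norms. Indeed, $G_j^{\rm all}$ decays rapidly in $\sqrt{N_j}y$, while $v_h$ vanishes to order $q$ at the origin. Hence the resonant components with index $l$, summed over $j$, cancel $\cT_l\cN_l(t,c_l)$ up to $\cO_l(N_l^{-1})$.
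\end{proof}

\begin{lem}\label{rem}
If $T$ is small and $j_0$ is large, then $\|\Pi_{\ge M}w(t)\|\le\frac12b(M)$ for all $M\ge1$. The choice of $T$ does not depend on $j_0$.
\end{lem}

\begin{proof}
By Lemma \ref{resid} and \eqref{env}, it suffices to prove $\|\Pi_{\ge M}r\|\le\frac14b(M)$. By \eqref{r} and \eqref{upt} we have $\|r\|\lesssim T$, which settles any fixed bounded range of $M$. Since $b$ is constant on $[M_j^-,M_j^+]$, we may assume that $M$ is large and lies in $[M_j^+,M_{j+1}^-]$ for some $j\ge0$. Then
\begin{equation}\label{gap}
\sqrt{N_j}\lesssim M^{1-\epsilon/5},\qquad M^{1+\epsilon/5}\lesssim\sqrt{N_{j+1}} .
\end{equation}
Put $L=\log M$ and $M_1=M^{1-\epsilon/(30\sigma)}$, so that $b(M_1)\le M^{\epsilon/10}b(M)$. Let
\[
w^-=\Pi_{<M_1}w,\qquad w^+=w-w^-,\qquad f=\chi_Mr .
\]
Call a function \emph{small} if its $L^2$ norm is $O(b(M))$. For example, $f$ is small. Summing Lemma \ref{ha}$(iii)$ over dyadic pieces gives
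\begin{equation}\label{logs}
\|\ell^Cw^+\|\le L^Cb(M_1),\quad\|\ell^Cf\|\le L^Cb(M),\quad\|\ell^C\chi_Mw_0\|\le L^CM^{-\frac14}b(M).
\end{equation}

\emph{Step 1: linearization.} We use Meyer's telescoping \cite{Me}. The difference $F(U+w^-)-F(U)$ is a sum of terms $G_{M'}\Pi_{[M'/2,M')}w$ over $M'=2^{-n}M_1\ge1$. Here $G_{M'}$ is the average of $F'$ on the segment from $U+\Pi_{<M'/2}w$ to $U+\Pi_{<M'}w$. By \eqref{wpt} and \eqref{beam}, $|\np^kG_{M'}|\lesssim\ell^C(M'+|y|^{-1})^k$. The Leibniz rule and Lemma \ref{ha}$(i)$, $(iii)$ give
\[
\|\chi_M(F(U+w^-)-F(U))\|\le L^C\sum_{M'}(M'/M)^{k_0}b(M')\le L^C\frac{M_1}Mb(M).
\]
So this term is small. Next,
\[
F(u)-F(U+w^-)=F'(U+w^-)w^++O(\ell^C|w^+|^2).
\]
The last term is small by \eqref{logs}, since $\|w^+\|_{L^\infty}\lesssim M_1^{-1/5}$.

\emph{Step 2: commutation.} Write $F'(U+w^-)=S_1+S_2$ with $S_1=F'(U_{\le j}+w^-)$. By \eqref{wpt}, \eqref{beam} and \eqref{gap}, we have $|S_1|\le L^C$ and $|\np S_1|\le L^CM^{1-\epsilon/5}$. Note that $\chi_Mw^+=f+\chi_Mw_0$. So Lemma \ref{ha}$(iv)$ and \eqref{logs} show that $\chi_M(S_1w^+)-S_1f$ is small.

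For $S_2$ we have $|S_2|\lesssim\ell^C$ and
\[
|S_2|\lesssim\sum_{l>j}L_l^C\rho_l\le L^CM^{-1-\epsilon/5}|y|^{-1}.
\]
By Lemma \ref{ha}$(iii)$, $\big\||S_2|g\big\|\le L^CM^{-\epsilon/5}\|g\|$ for admissible $g=\Pi_{\le M}g$. Apply this to $(1-\chi_M)w^+$ and to $(1-\chi_M)f$. With \eqref{logs}, we find that $S_2(w^+-f)$ and $|S_2|(1-\chi_M)f$ are small.

Now use \eqref{r}, the identity $\mathsf Pf=0$, and the fact that $F_u$ is real. Steps 1 and 2 yield
\begin{gather}
\|(i\partial_t+\Delta)f\|\le L^Cb(M),\label{feq}\\
\frac12\frac d{dt}\|f\|^2=\Im\int F_{\bar u}(U+w^-)\bar f^{\,2}+O(b(M)^2).\label{fen}
\end{gather}

\emph{Step 3: separation of the levels.} At a given $y$, let $l$ maximize $\rho_l(y)$. Since the $L_{l'}$ grow geometrically, $\rho_{l'}(y)\le N_{l'}^{-c}|y|^c$ for all $l'\ne l$. Using \eqref{wpt} and $F_{\bar u}(0)=0$, we get
\[
F_{\bar u}(U+w^-)=\sum_lF_{\bar u}(U_l)+O(1).
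\]
For $l\ge j+2$, use $|F_{\bar u}(U_l)|\le L_l^C\rho_l^2$ and split $f$ at frequency $M_l^-$. Lemma \ref{ha}$(iii)$ gives
\[
\|\rho_lf\|\lesssim N_l^{-1/2}M_l^-b(M)+b(M_l^-)\lesssim N_l^{-c}b(M),
\]
because $M\le M_{l-1}^-$. These levels contribute $O(b(M)^2)$ to \eqref{fen}.

\emph{Step 4: the levels $j_0\le l\le j+1$.} Let
\[
Q=-\Delta-\nu_l-\Omega_l(-i\partial_\theta-N_l).
\]
By \eqref{disp}, on $E_{n,m}$ we have
\[
Q=(n-N_l-q)^2+\Omega_l(n-q-m).
\]
By \eqref{lowest}, $Q\ge B_l^2$ on admissible functions annihilated by $\mathsf P_l$. Completing the square in $m$ also gives $Q\ge\omega^2-CN_l$. Use the first bound if $l=j+1$, and the second with \eqref{gap} if $l\le j$. In either case, $f$ lies in the spectral subspace $Q\ge B_{j+1}^2$.

The operator $\mathcal W(t)=e^{it(\Delta+Q)}$ is a rotation in $\theta$ times a constant phase, and $\cT_l(t)=\mathcal W(t)\cT_l(0)$. Put $\tilde f=\mathcal W(t)^{-1}f$ and $G=F_{\bar u}(\cT_l(0)c_l(t))$. Then $\int F_{\bar u}(U_l)\bar f^{\,2}$ is the complex conjugate of $\int\bar G\tilde f^2$. By Lemma \ref{slow} and \eqref{feq},
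\[
|G|+|\partial_tG|\le L^C,\qquad\|(i\partial_t-Q)\tilde f\|\le L^Cb(M).
\]
Define
\[
\mathcal B(t)=\int_0^\infty\!\!\int_{S^d}\bar G\,(e^{-sQ}\tilde f)^2\,d\theta\,dy\,ds .
\]
We have $\|e^{-sQ}\tilde f\|\le e^{-sB_{j+1}^2}\|f\|$ and $2(e^{-sQ}\tilde f)(Qe^{-sQ}\tilde f)=-\partial_s(e^{-sQ}\tilde f)^2$. Therefore
\[
|\mathcal B|+\Big|\frac{d\mathcal B}{dt}+i\int\bar G\tilde f^2\Big|\le L^CB_{j+1}^{-2}b(M)^2 .
\]
There are $O(L)$ levels $l$ in this step, and none unless $j+1\ge j_0$. After integration in time, their total contribution to \eqref{fen} is $O(B_{j_0}^{-1}b(M)^2)$.

Altogether, $\|\Pi_{\ge M}r\|^2\le\|f\|^2\le C(T+B_{j_0}^{-1})b(M)^2$.
\end{proof}

This proves Proposition \ref{apriori}. All the estimates above now hold on $[0,T]$.

\medskip
\noindent{\bf Part II. The cascade.}

Increase $j_0$ so that $\tau_{j_0-1}\le T$. Definition \ref{class} implies that $A^{-1-\alpha}F(A\,\cdot)\to\varsigma|\cdot|^\alpha(\cdot)$ in $C^1_{\rm loc}(\mathbb C)$ as $A\to\infty$. Together with \eqref{pert}, this gives
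\begin{equation}\label{C1}
\lambda_j^{-1}\cN_j(t,\cdot)\to\cN_\infty\quad\text{in }C^1(\{|h|\le3\})\text{ as }j\to\infty,
\end{equation}
uniformly in all the other parameters. As long as $\|c_j\|_{L^\infty}\le3$, equation \eqref{red} therefore gives
\[
\frac d{dt}\|\partial_\vartheta c_j\|\le\Gamma\lambda_j\|\partial_\vartheta c_j\|+CN_j^{-1/20}.
\]
Let $\mc_j(t)$ be the mean of $c_j(t,\cdot)$. Since $\partial_\vartheta c_j(0)=0$, Gronwall's inequality and \eqref{par} show that, for $0\le t\le\tau_{j-1}$,
\begin{equation}\label{mean}
\|c_j-\mc_j\|_{L^\infty}\le N_j^{-\frac1{25}},\quad|\mc_j|=1+O(N_j^{-c}),\quad i\dot\mc_j=\cN_j(t,\mc_j)+O(N_j^{-\frac1{30}}).
\end{equation}

Define $\cC_l(c)\in h_2^\perp$ by
\[
\langle\cC_l(c),h\rangle=-i\lambda_l^{-1}\int_{\mathbb R^D}\big(F_u(A_lv_c)-F_u(0)\big)h_2\bar h\,dy,\qquad h\in h_2^\perp .
\]
This map vanishes on $\mathbb Ch_2$. Since $\alpha\le2$, we have
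\[
|F_u(u)-F_u(0)|\lesssim|u|^\alpha,\qquad|F_u(u+u')-F_u(u)||u|\lesssim|u'|(|u|+|u'|)^\alpha .
\]
It follows that, on $\frac12\le|c|\le2$,
\begin{equation}\label{Cl}
\cC_l\to\cC\text{ uniformly},\qquad|\cC_l(c)|\lesssim|P^\perp c| .
\end{equation}
In what follows, terms that refer to a level outside $[j_0,j_1]$ are zero.

\begin{lem}\label{couple}
For $\upsilon\in\mathbb C$ with $|\upsilon|\le2$, and for $t\le T$,
\begin{multline*}
P^\perp\cN_j(t,\upsilon h_2)=i\upsilon\lambda_{j+1}\eta_j\int_{\mathbb T}\cC_{j+1}(c_{j+1})\,d\vartheta\\
+O\big(\eta_jK_j^{-1/2}+L_j^CK_{j-1}^{-q}\|P^\perp c_{j-1}\|_{L^\infty}\big).
\end{multline*}
\end{lem}

\begin{proof}
Put $V=A_j\upsilon v_{h_2}$. Write $\zeta_j=\zeta^-+\sum_{l>j}\zeta^l$, where $\zeta^-$ contains the levels below $j$. Let $\zeta^*$ be the term of level $j-1$ with $c_{j-1}$ replaced by its projection onto $\mathbb Ch_2$. Then $F(V+\zeta^*)$ is fixed by all $\mathsf R_\varphi$, so $P^\perp\Theta F(V+\zeta^*)=0$. Since $\E\zeta^-=\E\zeta^*=0$, Taylor's formula gives
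\begin{align*}
|\E F(V+\zeta^-)-\E F(V+\zeta^*)|&\le L_j^C\,\E\big[(|\zeta^-|+|\zeta^*|)|\zeta^--\zeta^*|\big]\\
&\le L_j^C\langle y\rangle^{2q}K_{j-1}^{-q}\big(\|P^\perp c_{j-1}\|_{L^\infty}+K_{j-2}^{-q/2}\big).
\end{align*}
This is within the stated error, because $q\ge100D$.

Now add the levels $l>j$ one at a time. Let $S=\zeta^-+\sum_{j<l'<l}\zeta^{l'}$. The increment $\E[F(V+S+\zeta^l)-F(V+S)]$ vanishes when $V=0$, by gauge invariance. So it equals
\[
\int_0^1\E\big[F'(sV+S+\zeta^l)-F'(sV+S)\big]V\,ds=O\big(L_l^C\,\E|\zeta^l|\,|V|\big).
\]
Its pairing with $v_h$ is $O(L_l^C(N_j/N_l)^{q+D/2})$. The sum over $l\ge j+2$ is thus $O(\eta_jK_j^{-1})$.

For $l=j+1$, substitute $y=Y/\sqrt{K_j}$ in the pairing. This produces the factor $\eta_j$. Moreover,
\[
sV+S=O(L_j^CK_j^{-q/2}|Y|^q),\quad e^{-|y|^2}=1+O(|Y|^2/K_j),\quad\E F_{\bar u}(\zeta^{j+1})=0 .
\]
We obtain the main term, with an error $O(L_j^C\eta_jK_j^{-1})$.
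\end{proof}

From now on, $c_j^0=h_2$ for all $j<j_1$. Lemma \ref{couple} at level $j-1$ gives the rough bound $|P^\perp\cN_{j-1}(t,\upsilon h_2)|\le L_j^CK_{j-2}^{-q}$. Apply Gronwall's inequality to $|P^\perp\mc_{j-1}|$, using \eqref{C1}, \eqref{mean} and \eqref{par}. This gives
\[
\|P^\perp c_{j-1}(t)\|_{L^\infty}\le K_j^{-q/2}\qquad(0\le t\le\tau_j).
\]
So on this interval, the whole error in Lemma \ref{couple} at level $j$ is $O(\eta_jK_j^{-1/2})$.

Write $\mc_j=\upsilon(h_2+x_j)$ with $x_j\in h_2^\perp$. As long as $x_j$ is small, \eqref{mean} gives
\[
i\upsilon\dot x_j=P^\perp\cN_j(t,\mc_j)-\langle\cN_j(t,\mc_j),h_2\rangle x_j+O(N_j^{-1/30}).
\]
Expand around $\upsilon h_2$, using \eqref{C1}, Lemma \ref{couple}, and \eqref{mean} at level $j+1$. For $t\le\tau_j$ we obtain
\begin{equation}\label{chain}
\lambda_j^{-1}\dot x_j=\mathcal Ax_j+R\eta_j\cC_{j+1}(\mc_{j+1})+o(1)|x_j|+O(\eta_jK_j^{-1/2}).
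\end{equation}
Here $o(1)$ tends to zero, uniformly, as $j_0\to\infty$ and $|x_j|\to0$.

Let $x'$ be the component of $x$ in $\ker\xi$, and fix $C_0$ with $|x|\le C_0\max(|\xi(x)|,|x'|_*)$. Fix a large $C_1$ and a small $\delta>0$, and consider the region
\[
\mathcal K_j=\{x:\ \max(|x'|_*,C_1\eta_j)\le|\xi(x)|\le\delta\}.
\]
By Lemma \ref{model}$(i)$, \eqref{Cl} and \eqref{chain}, the constants $C_1$ and $\delta$ can be chosen so that, for large $j_0$, $t\le\tau_j$ and $x_j$ in or near $\mathcal K_j$,
\begin{equation}\label{cone}
\frac d{dt}|\xi(x_j)|\ge\frac34\gamma\lambda_j|\xi(x_j)|,\qquad\frac d{dt}|x_j'|_*\le\frac14\gamma\lambda_j|\xi(x_j)| .
\end{equation}
We also take $\delta$ so small that the $o(1)$ in \eqref{chain} is at most $1$ for $|x_j|\le2C_0\delta$. Suppose that $x_j$ lies in $\mathcal K_j$ at some time not later than $\tau_j/3$. By \eqref{cone}, it stays there until $|\xi(x_j)|=\delta$. This takes at most an additional time $\frac4{3\gamma\lambda_j}\log\frac1{\eta_j}=\frac23\tau_j$.

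For the top level, choose the unit vector $c_{j_1}^0$ to be a positive multiple of $h_2+x$, where $x\in E^u$ and $|\xi(x)|=C_1\eta_{j_1}$.

\begin{prop}\label{cascade}
If $j_0$ is large, then for all $j_1\ge j\ge j_0$ there is $t_j\in(0,\tau_j]$ such that
\begin{equation}\label{Pj}
|\xi(x_j(t_j))|=\delta,\qquad|x_j(t)|\le C_0\delta e^{\gamma\lambda_j(t-t_j)/2}+\eta_j^{1/2}\quad(0\le t\le t_j).
\end{equation}
\end{prop}

\begin{proof}
For $j=j_1$ this follows from \eqref{cone}. Suppose that the proposition is false. Then there is a sequence of triples $j_0\le j<j_1$ with $j_0\to\infty$, for which \eqref{Pj} holds at level $j+1$ and fails at level $j$. All limits below are taken along subsequences of this sequence.

By \eqref{chain}, $|x_{j+1}(t)|\lesssim\eta_{j+1}e^{\Gamma\lambda_{j+1}t}$ on $[0,t_{j+1}]$. Hence $\lambda_{j+1}t_{j+1}\to\infty$. By \eqref{C1} and \eqref{mean}, the functions $s\mapsto\mc_{j+1}(t_{j+1}+s/\lambda_{j+1})$ converge locally uniformly on $\mathbb R$ to a unit solution $c_\infty$ of \eqref{ode}. By \eqref{Pj} at level $j+1$ and Lemma \ref{model}$(ii)$,
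\[
c_\infty=e^{i\psi}\mathsf R_\varphi c_*(\cdot+s_*)
\]
for some $\psi$, $\varphi$ and $s_*$.

Put $\hat x(s)=\eta_j^{-1}x_j(t_{j+1}+s/\lambda_j)$. This function vanishes at $s_-=-\lambda_jt_{j+1}$, and $e^{\Gamma|s_-|}\le K_{j+1}^{1/100}$ by \eqref{par}. From \eqref{chain}, \eqref{Cl} and \eqref{Pj} at level $j+1$ we get
\[
\Big|\frac{d\hat x}{ds}\Big|\le\Gamma|\hat x|+C\min(1,e^{\gamma Rs/2})+CK_j^{-1/2}.
\]
Since $\gamma R/2>\Gamma$, Gronwall's inequality gives, for each fixed $S>0$ and all large $j$,
\begin{equation}\label{xhat}
|\hat x(s)|\le C_S\big(e^{\gamma Rs/2}+K_j^{-1/4}\big)\qquad(s_-\le s\le S).
\end{equation}
So $\hat x$ converges locally uniformly to
\[
\hat x_\infty(s)=R\int_{-\infty}^se^{(s-s')\mathcal A}\,\cC(c_\infty(Rs'))\,ds' .
\]
For $s\ge0$, the component of $\hat x_\infty(s)$ in $\ker\xi$ is $O(1+s)$. The map $\cC$ is phase invariant and commutes with $\mathsf R_\varphi$. Therefore
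\[
\lim_{s\to+\infty}e^{-\Lambda s}\xi(\hat x_\infty(s))=e^{-2i\varphi+\Lambda s_*/R}\int_{\mathbb R}e^{-\Lambda s/R}\xi\big(\cC(c_*(s))\big)\,ds,
\]
which is nonzero by \eqref{laplace}. So $|\xi(\hat x_\infty(s))|$ grows exponentially.

Hence there is a fixed $S$ such that $x_j$ lies in $\mathcal K_j$ at time $t_{j+1}+S/\lambda_j$, for all large $j$ in the sequence. By \eqref{par}, this time is less than $\tau_j/3$. Before it, $|x_j|\le C_S\eta_j\le\eta_j^{1/2}$ by \eqref{xhat}. After it, \eqref{cone} applies. Thus \eqref{Pj} holds at level $j$, which is a contradiction.
\end{proof}

\noindent{\bf Part III. Passage to the limit.}

Fix a large $j_0$, and let $u^{(n)}$ be the solution of Part II with $j_1=n$. For every $s<D/4$, its datum converges in $H^s$ to
\[
\phi=\sum_{j\ge j_0}A_jz^{N_j}h_2(\sqrt{N_j}Z),
\]
since the $j$-th term has norm at most $L_j^CN_j^{s-D/4}$. In particular, $\|\phi\|_{H^{s_0}}<\varepsilon_0$ if $j_0$ is large. Note that $\mathsf R_\varphi\phi=\phi$ for all $\varphi$.

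On $[0,T]$ we have $\|U_j\|_{H^s}\le L_j^CN_j^{s-D/4}$. Since $\omega^2\ge Dn'$ on harmonics of degree $n'$, we also have $\|w\|_{H^{D/4}}\lesssim\|\omega^{D/2}w\|\lesssim1$. So $u^{(n)}$ is bounded in $C([0,T],H^s)$ for each $s<D/4$. By \eqref{upt}, it is bounded in every $L^p$ with $p<\infty$, and $\partial_tu^{(n)}$ is bounded in $H^{-2}$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges in $\mathcal X_T$ to a solution $u$ of \eqref{nls} with $|u|\lesssim\ell^C$. Put
\[
u_\varphi=\mathsf R_\varphi u=\lim\mathsf R_\varphi u^{(n)} .
\]
These are solutions with the same datum $\phi$, and they satisfy $(ii)$ and $(iii)$.

It remains to prove $(i)$. Fix $j\ge j_0$. The functions $U_l$ with $l\ne j$ have no $\theta$-frequency equal to $N_j$. So by \eqref{wpt}, the projection of $u^{(n)}(t)$ onto $z^{N_j}\cV$ is
\[
A_je^{-i\nu_jt}z^{N_j}h(\sqrt{N_j}Z),\qquad h=\mc_j(t)+O(N_j^{-1/10}).
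\]
At the time $t_j=t_j^{(n)}\le\tau_j$ of Proposition \ref{cascade}, we therefore have
\[
|\langle h,h_0\rangle|+|\langle h,h_4\rangle|\ge\delta/2 .
\]
Along a subsequence, $t_j^{(n)}$ converges to some $t_j^*\le\tau_j$, and the same lower bound holds for $u(t_j^*)$. The operator $\mathsf R_\varphi$ multiplies these two coefficients by $e^{-2i\varphi}$ and $e^{2i\varphi}$. Hence the functions $u_\varphi(t_j^*)$, $\varphi\in[0,\pi)$, are pairwise distinct. Since $\tau_j\to0$, this gives $(i)$, and Theorem \ref{main} is proved. \qed

\end{document}
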